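\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\mC}{\mathbb C}
\newcommand{\mE}{\mathbb E}
\newcommand{\mF}{\mathbb F}
\newcommand{\mZ}{\mathbb Z}
\DeclareMathOperator{\WL}{WL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[The number of strongly regular graphs]{There are $2^{o(n^2)}$ strongly regular graphs on $n$ vertices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Several constructions produce large families of strongly regular graphs. We prove that, nevertheless, the number of such graphs on $n$ vertices is at most $2^{n^2/(\log n)^{1/12}}$ for large $n$. The same bound holds for the number of association schemes and of Hadamard matrices of order $n$, and for the number of graphs that the $2$-dimensional Weisfeiler-Leman algorithm does not distinguish from any given $n$-vertex graph.
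\end{abstract}

\maketitle

\section{Introduction}

A $k$-regular graph on $n$ vertices is \emph{strongly regular} with parameters $(n,k,\lambda,\mu)$ if adjacent vertices have $\lambda$ common neighbors and distinct nonadjacent vertices have $\mu$ of them; see \cite{BvM} for the general theory. The $2$-dimensional Weisfeiler-Leman algorithm learns nothing about such a graph except its parameters. Thus strongly regular graphs with equal parameters form the standard examples of families of $\WL_2$-equivalent graphs.

These families can be large. For square $n$, Latin squares give $n^{\mathsf{\Omega}(n)}$ pairwise nonisomorphic graphs, and there are further prolific constructions \cite{Cam,FdF,Muz}. Among the graphs of \cite{FdF}, Cai, Guo, Gavrilyuk, and Ponomarenko \cite{CGGP} found $n^{\mathsf{\Omega}(n^{2/3})}$ graphs with the same parameters and with Weisfeiler-Leman dimension at most $4$. Recently Novotn\'y \cite{Nov} and Dbouk, Germany, Mouawad, and Najem \cite{DGMN} proved that the largest Weisfeiler-Leman dimension of a strongly regular graph has order $\log n$. None of these results says how large a family of strongly regular graphs can be.

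The upper bounds known to us rest on linear algebra and have the form $2^{cn^2}$ with a constant $c>0$, as does the number of all graphs. The closely related problem of counting Hadamard matrices is in the same state. Ferber, Jain, and Zhao \cite{FJZ} lowered the elementary bound $2^{n(n+1)/2}$ to $2^{(1-c)n^2/2}$ for some $c>0$, and singled out a bound of the form $2^{o(n^2)}$ as a goal. Our main result gives such a bound.

\begin{theorem}\label{T1}
For every large enough $n$, the number of strongly regular graphs with vertex set $\{1,\ldots,n\}$ is at most
\begin{equation}\label{bound}
2^{\,n^2/(\log n)^{1/12}}.
\end{equation}
The same bound holds for the number of distance-regular graphs, and for the number of homogeneous coherent configurations (association schemes) of arbitrary rank, on this set.
\end{theorem}

In fact, no family of $\WL_2$-equivalent graphs is larger, whether or not its members have any regularity.

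\begin{theorem}\label{T2}
For every large enough $n$ and every graph $X$ with vertex set $\{1,\ldots,n\}$, the number of graphs on this set that are $\WL_2$-equivalent to $X$ is at most \eqref{bound}.
\end{theorem}

In other words, the $2$-dimensional algorithm determines every graph up to $o(n^2)$ bits. This fails in dimension one: color refinement does not distinguish regular graphs of equal order and degree, and for a suitable degree there are $2^{(1/2-o(1))n^2}$ of them.

Both theorems are deduced from the following statement, which says that a $0/1$ matrix is almost determined by its Gram matrix.

\begin{theorem}\label{T3}
For any two distinct $i,j\in\{1,\ldots,n\}$, let $\Lambda_{ij}$ be a set of at most $2^{(\log n)^{1/3}}$ integers. Let $\cM$ be the set of all $n\times n$ matrices with entries $0$ and $1$ whose rows $x_1,\ldots,x_n$ satisfy $\langle x_i,x_j\rangle\in\Lambda_{ij}$ for all $i\ne j$. Then
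$$
|\cM|\le 2^{\,O(n^2\log\log n/(\log n)^{1/11})}.
$$
\end{theorem}

\begin{corollary}\label{C1}
For every large enough $n$, the number of Hadamard matrices of order $n$ and the number of symmetric designs on $n$ points are at most \eqref{bound}.
\end{corollary}

Theorem~\ref{T3} is best possible up to the power of the logarithm. Indeed, for $t=\lfloor n/\log n\rfloor$ there are $2^{tn}$ matrices that vanish outside the first $t$ rows, and they have at most $(n+1)^{t^2/2}$ different arrays of off-diagonal inner products. So some choice of singletons $\Lambda_{ij}$ gives $\log|\cM|\ge(1/2-o(1))n^2/\log n$.

We do not claim anything similar for Theorems~\ref{T1} and~\ref{T2}. The constructions known to us yield only $2^{n(\log n)^{O(1)}}$ strongly regular graphs, and it remains open whether there are at most $2^{n^{2-c}}$ for some $c>0$. By the above example, this cannot follow from a statement as general as Theorem~\ref{T3}. Note also that \eqref{bound} is of interest only for dense graphs; for the parameters in \cite{CGGP}, counting all regular graphs of the given degree does better.

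\smallskip

The main work is the proof of Theorem~\ref{T3}. We expose $o(n)$ rows of a random matrix in $\cM$. After this, two further rows typically have small mutual information, as in the correlation rounding of \cite{RT}. Hence the inner product of \emph{independent} copies of these rows is highly concentrated. A theorem of Rao and Yehudayoff \cite{RY} forbids such concentration when the two entropies add up to noticeably more than $n$. Below this threshold it does occur, for instance for orthogonal subspaces.

In Section~\ref{S3} we show that, modulo a prime $q$, concentration always comes from orthogonal subspaces. The argument adapts the approximate duality method of Ben-Sasson, Lovett, and Ron-Zewi \cite{BLR}, extended to residue rings in \cite{BDL}, and uses the polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners, and Tao \cite{GGMT}. The additional point is that we start from a large power of $q$ and lose only a power of its logarithm. In Section~\ref{S4} we observe that among many almost orthogonal subspaces one is almost isotropic. Such a subspace contains few $0/1$ vectors, as in the work of Frankl and Odlyzko \cite{FO}. In Section~\ref{S5} we pass to arbitrary coherent configurations: $o(n)$ vertices determine the action of all characters of small multiplicity, and this leaves a short list of possible relations for each pair of vertices.

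\section{Coherent configurations, entropy, and sumsets}

\subsection{Notation}
Throughout, $\Omega=\{1,\ldots,n\}$, where $n$ exceeds a suitable absolute constant. Logarithms are to base $2$, and implied constants are absolute. We write $\langle x,y\rangle=\sum x_iy_i$ over any commutative ring, and $e(\theta)=\exp(2\pi i\theta)$.

Let $q$ be a prime and $V$ a subspace of $\mF_q^n$. For a finitely supported probability measure $\sigma$ on $\mZ^n$ or on $(\mZ/q^j\mZ)^n$, we denote by $\|\sigma\|_V$ the largest mass that the reduction of $\sigma$ modulo $q$ gives to a coset of $V$.

\subsection{Coherent configurations}
A \emph{coherent configuration} is a pair $\cX=(\Omega,S)$, where $S$ is a partition of $\Omega^2$ into \emph{basis relations} with the following properties. The diagonal is a union of basis relations, the set $S$ is closed under transposition $s\mapsto s^*$, and for $r,s,t\in S$ the \emph{intersection number}
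$$
c_{rs}^t=|\{\gamma\colon (\alpha,\gamma)\in r,\ (\gamma,\beta)\in s\}|
$$
is the same for all $(\alpha,\beta)\in t$. A \emph{fiber} is a set $\Delta\subseteq\Omega$ whose diagonal $1_\Delta$ is a basis relation, and $\cX$ is \emph{homogeneous} if $\Omega$ is a fiber. The adjacency matrices $A_s$, $s\in S$, form a basis of the \emph{adjacency algebra} of $\cX$. This is a complex matrix algebra closed under conjugate transposition, and hence semisimple.

An \emph{algebraic isomorphism} is a bijection between the sets of basis relations of two coherent configurations that preserves the intersection numbers. It respects transposition, the fibers, and their sizes. We refer to \cite{CP} for these facts.

For a graph $X=(\Omega,E)$, let $\WL(X)$ be the coarsest coherent configuration in which $E$ is a union of basis relations. If $X$ and $X'=(\Omega,E')$ are $\WL_2$-equivalent, that is, not distinguished by the $2$-dimensional Weisfeiler-Leman algorithm, then there is an algebraic isomorphism $\WL(X)\to\WL(X')$ that takes $E$ to $E'$; see \cite[Section~2]{FKV}.

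\subsection{Entropy}
We denote entropy, mutual information, and relative entropy by $H$, $I$, and $D$, and use their chain rules \cite{CT}. We need two more standard facts. If $Z$ takes positive integer values, then
\begin{equation}\label{geom}
H(Z)\le\log\mE Z+2.
\end{equation}
If a probability measure $\rho$ is supported on a set to which a probability measure $\rho'$ gives mass at most $2^{-d}$, then
\begin{equation}\label{KL}
D(\rho\,\|\,\rho')\ge d.
\end{equation}

\subsection{Sumsets}
All sets in this subsection are nonempty subsets of a finite abelian group, and $K\ge2$. The following are Ruzsa's triangle inequality, the Pl\"unnecke--Ruzsa inequality, and the Balog--Szemer\'edi--Gowers theorem; see \cite[Chapters~2 and~6]{TV}.
\begin{enumerate}
\item[(S1)] $|A-C|\,|B|\le|A-B|\,|B-C|$.
\item[(S2)] If $|A+A|\le K|A|$, then any signed sum of $l$ copies of $A$ has at most $K^l|A|$ elements.
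\item[(S3)] If $a_1-a_2=a_3-a_4$ has at least $|A|^3/K$ solutions in $A$, then some $A'\subseteq A$ satisfies $|A'|\ge K^{-O(1)}|A|$ and $|A'+A'|\le K^{O(1)}|A'|$.
\end{enumerate}

\begin{theorem}[\cite{GGMT}]\label{PFR}
Let $q$ be a prime, $A\subseteq\mF_q^n$, and $|A+A|\le K|A|$. Then $A$ is covered by at most $K^{O(q^3)}$ cosets of a subspace $V$ with $|V|\le|A|$.
\end{theorem}

Put $m\cdot A=\{ma\colon a\in A\}$. The next lemma is a version of Bukh's bound for sums of dilates \cite{Bukh}.

\begin{lemma}\label{dil}
If the ambient group has odd order and $|A+A|\le K|A|$, then $|A-m\cdot A|\le K^{2+6\log m}|A|$ for every integer $m\ge1$.
\end{lemma}
\begin{proof}
Put $f(l)=|A-l\cdot A|$. By (S2), we have $f(1)\le K^2|A|$ and $|A-A-A|\le K^3|A|$. Multiplication by $2$ is an automorphism, so (S1) applied to $A$, $2\cdot A$, $2l\cdot A$ gives $f(2l)\le K^3f(l)$. Since $A-(l+1)\cdot A\subseteq (A-A)-l\cdot A$, the same inequality applied to $A-A$, $A$, $l\cdot A$ gives $f(l+1)\le K^3f(l)$. Finally, $m$ is obtained from $1$ by at most $2\log m$ doublings and increments.
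\end{proof}

\section{Concentration and approximate duality}\label{S3}

\begin{theorem}\label{dual}
Let $q$ be an odd prime, $Q\le n$ a positive power of $q$, and $\sigma,\tau$ finitely supported probability measures on $\mZ^n$. Assume that for independent $x$ and $y$ with laws $\sigma$ and $\tau$, the number $\langle x,y\rangle$ takes some value with probability at least $2/Q$. Then there is a subspace $V$ of $\mF_q^n$ such that
$$
\|\sigma\|_V\ge2^{-d}\quad\text{and}\quad\|\tau\|_{V^\perp}\ge2^{-d},\qquad
d=O\Bigl((q^3+\log Q)\,\frac{n\log Q}{\log n}\Bigr).
$$
\end{theorem}
\begin{proof}
Fourier inversion modulo $Q$ gives
$$
\sum_{a=0}^{Q-1}\bigl|\mE\, e(a\langle x,y\rangle/Q)\bigr|\ge2,
$$
so some term with $a\ne0$ is at least $1/Q$. For this $a$, write $a/Q=u/(qm)$, where $q\nmid u$ and $m\ge1$ is a power of $q$. Put $G=(\mZ/qm\mZ)^n$ and regard $\sigma$ as a measure on $G$. For $x\in G$ and $\eta>0$, set
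$$
\varphi(x)=\sum_y\tau(y)\,e\bigl(u\langle x,y\rangle/(qm)\bigr),\qquad
\Spec(\eta)=\{x\in G\colon|\varphi(x)|\ge\eta\}.
$$
Let $\eta_0=1/(2Q)$ and $\eta_{l+1}=\eta_l^2/2$. The $\sigma$-average of $|\varphi|$ is at least $2\eta_0$, so $\sigma(\Spec(\eta_0))\ge\eta_0$. Let $\sigma_0$ be $\sigma$ conditioned on $\Spec(\eta_0)$. Put $t=\lfloor(\log n)/3\rfloor$, and note that $\eta_t\ge(4n)^{-n^{1/3}}$.

\medskip
{\bf Claim.} {\it There are nonempty sets $A_l\subseteq\Spec(\eta_l)$, $1\le l\le t$, such that the uniform measures $\sigma_l$ on them satisfy
\begin{equation}\label{dom}
\sigma_{l+1}\le2^{\sqrt n}\rho_l\qquad(0\le l<t)
\end{equation}
pointwise, where $\rho_l$ is the law of the difference of two independent samples from $\sigma_l$.}

\begin{proof}
Suppose that $\sigma_l$ has been constructed. Choose complex numbers $b_x$ of modulus one with $b_x\varphi(x)=|\varphi(x)|$. Let $x,x'$ have law $\sigma_l$ and let $y$ have law $\tau$, all independently. By the Cauchy--Schwarz inequality,
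$$
\eta_l^2\le\bigl|\mE_y\mE_x\, b_x\,e\bigl(u\langle x,y\rangle/(qm)\bigr)\bigr|^2
\le\mE_{x,x'}|\varphi(x-x')|.
$$
Hence $\rho_l(\Spec(\eta_{l+1}))\ge\eta_{l+1}$. Discard the elements of $\Spec(\eta_{l+1})$ of $\rho_l$-mass less than $\eta_{l+1}/(2|G|)$. Since $\log|G|\le n\log n$, the remaining elements fall into at most $n^2$ classes, in each of which the masses differ by a factor of at most $2$. Some class $A_{l+1}$ has mass at least $\eta_{l+1}/(2n^2)$. Then $\sigma_{l+1}\le(4n^2/\eta_{l+1})\rho_l$, which implies \eqref{dom}.
\end{proof}

As $|A_1|\ge1$ and $|A_t|\le Q^n$, there is an index $1\le i<t$ with $|A_{i+1}|\le Q^{n/(t-1)}|A_i|$. By \eqref{dom}, we have $\rho_i(A_{i+1})\ge2^{-\sqrt n}$, whence
$$
\sum_x\rho_i(x)^2\ge 2^{-2\sqrt n}\,Q^{-n/(t-1)}\,|A_i|^{-1}.
$$
Multiplied by $|A_i|^4$, the left-hand side is the number of solutions in (S3) for the set $A_i$. So there are $A\subseteq A_i$ and $K\ge2$ such that
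$$
|A|\ge|A_i|/K,\qquad|A+A|\le K|A|,\qquad\log K=O(n\log Q/\log n).
$$

Let $\pi\colon G\to\mF_q^n$ be the reduction modulo $q$, and let $F$ be a largest intersection of $A$ with a coset of its kernel. Then $|A|\le|\pi(A)|\,|F|$ and
$$
|\pi(A)+\pi(A)|\,|F|\le|A+A+A|\le K^3|A|.
$$
Thus $|\pi(A)+\pi(A)|\le K^3|\pi(A)|$. By Theorem~\ref{PFR}, the set $\pi(A)$ is covered by at most $K_1=K^{O(q^3)}$ cosets of a subspace $V$ with $|V|\le|\pi(A)|$. We verify that $V$ is as required.

First, $\|\sigma_i\|_V\ge1/(KK_1)$. By \eqref{dom}, we have
$$
\|\sigma_{l+1}\|_V\le2^{\sqrt n}\|\rho_l\|_V\le2^{\sqrt n}\|\sigma_l\|_V
$$
for every $l<t$, and also $\|\sigma_0\|_V\le\|\sigma\|_V/\eta_0$. Therefore
\begin{equation}\label{sig}
\|\sigma\|_V\ge\eta_0\,2^{-t\sqrt n}/(KK_1).
\end{equation}

Next, the rule $\pi(x)\mapsto mx$ defines an injective homomorphism $\mF_q^n\to G$. Let $U$ be the image of $V$. The set $m\cdot A$ has $|\pi(A)|\ge|U|$ elements and is covered by at most $K_1$ cosets of $U$. So it has a subset $B$ of size at least $|U|/K_1$ that lies in one coset. If $A$ meets exactly $N$ cosets of $U$, then Lemma~\ref{dil} yields
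$$
N|U|/K_1\le|A-B|\le K_2|A|,\qquad\text{where } K_2=K^{2+6\log m}.
$$
Hence some coset $U'$ of $U$ contains at least $|A|/N\ge|U|/(K_1K_2)$ elements of $A$. All of them belong to $\Spec(\eta_i)$, so
$$
\frac{\eta_i^2}{K_1K_2}\le\mE_{x\in U'}|\varphi(x)|^2
=\sum_{y,y'}\tau(y)\tau(y')\,\mE_{x\in U'}\,e\bigl(u\langle x,y-y'\rangle/(qm)\bigr).
$$
The last average has the same modulus as $\mE_{v\in V}\,e(u\langle v,y-y'\rangle/q)$. Since $q\nmid u$, it vanishes unless the reduction of $y-y'$ lies in $V^\perp$. Consequently,
\begin{equation}\label{tau}
\|\tau\|_{V^\perp}\ge\eta_t^2/(K_1K_2).
\end{equation}
The numbers $t\sqrt n$ and $\log(1/\eta_t)$ are $O(n/\log n)$, and $m\le Q$. Thus the theorem follows from \eqref{sig} and \eqref{tau}.
\end{proof}

\section{Matrices with prescribed inner products}\label{S4}

Throughout this section,
$$
\delta=(\log n)^{-1/11},\qquad L=\lceil\delta^{-1}\rceil,
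$$
$q$ is a prime with $\delta^{-1}\le q\le2\delta^{-1}$, and $Q$ is the least power of $q$ such that $\log Q\ge2\delta^{-4}+1$. Then $\log Q=O(\delta^{-4})$ and $Q\le n$. The number $d$ in Theorem~\ref{dual} satisfies
\begin{equation}\label{d}
d=O(\delta^{-8}n/\log n)=O(\delta^3n).
\end{equation}
We regard $\{0,1\}^n$ as a subset of both $\mZ^n$ and $\mF_q^n$.

\subsection{Spread measures}
We say that a probability measure $\sigma$ on $\{0,1\}^n$ is \emph{spread} if there is an affine subspace $W$ of $\mF_q^n$ such that $\sigma(W)=1$ and
\begin{equation}\label{spread}
\sigma(W')\le2^{-\delta(\dim W-\dim W')}
\end{equation}
for every affine subspace $W'\subseteq W$. Conditions of this kind are familiar from density increment arguments, see, e.g., \cite{KM}.

\begin{lemma}\label{part}
Let $\sigma$ be a probability measure on $\{0,1\}^n$. Then $\supp\sigma$ has a partition such that $\sigma$ conditioned on any part is spread, and the part containing a sample from $\sigma$ has entropy at most $\delta n+2$.
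\end{lemma}
\begin{proof}
We remove the parts one at a time. If a nonempty set $B\subseteq\supp\sigma$ remains, choose an affine subspace $W$ maximizing $\sigma(B\cap W)\,2^{-\delta\dim W}$, and let $B\cap W$ be the next part. By maximality, the conditioned measure satisfies \eqref{spread}, and $\sigma(B\cap W)\ge2^{-\delta n}\sigma(B)$.

Let $Z$ be the index of the part containing a sample from $\sigma$. Then $Z>l$ with probability at most $(1-2^{-\delta n})^l$. So $\mE Z\le2^{\delta n}$, and we are done by \eqref{geom}.
\end{proof}

Two probability measures on $\{0,1\}^n$ are said to be \emph{linked} if they satisfy the assumption of Theorem~\ref{dual} with our choice of $Q$.

\begin{lemma}\label{clique}
There is an absolute constant $C$ with the following property. If $\sigma_1,\ldots,\sigma_L$ are pairwise linked spread measures, then
\begin{equation}\label{small}
\log|\supp\sigma_i|\le C\delta n\log(1/\delta)
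\end{equation}
for at least one $i$.
\end{lemma}
\begin{proof}
Let $W_i$ be an affine subspace witnessing that $\sigma_i$ is spread, and let $V_i=W_i-W_i$. Denote by $r_{ij}$ the rank of the form $\langle\cdot,\cdot\rangle$ on $V_i\times V_j$.

Let $i\ne j$, and let $V$ be the subspace given by Theorem~\ref{dual} for $\sigma_i$ and $\sigma_j$. Some coset of $V$ has $\sigma_i$-mass at least $2^{-d}$, and it meets $W_i$ in a coset of $V\cap V_i$. By \eqref{spread}, the codimension of $V\cap V_i$ in $V_i$ is at most $d/\delta$. The same holds for $V^\perp\cap V_j$ in $V_j$. These two subspaces are orthogonal, so \eqref{d} gives
$$
r_{ij}\le2d/\delta=O(\delta^2n).
$$

Choose a basis in each $V_i$, and consider the Gram matrix over $\mF_q$ of all the chosen vectors. It has rank at most $n$, and its blocks have ranks $r_{ij}$. Subtracting the off-diagonal blocks, we obtain
$$
\sum_ir_{ii}\le n+\sum_{i\ne j}r_{ij}=O(n).
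$$
Fix $i$ with $r_{ii}=O(\delta n)$.

The set $W_i$ is a union of $q^{r_{ii}}$ cosets of $V_i\cap V_i^\perp$. If $x,x'\in\{0,1\}^n$ lie in the same coset, then their Hamming distance, which equals the integer $\langle x-x',x-x'\rangle$, is divisible by $q$. By a theorem of Delsarte \cite{Del}, a binary code of length $n$ with at most $s$ distinct nonzero distances has at most $\sum_{l\le s}\binom nl$ words. Thus
$$
|\supp\sigma_i|\le q^{r_{ii}}\sum_{l\le n/q}\binom nl\le q^{r_{ii}}(3q)^{n/q},
$$
which proves \eqref{small}.
\end{proof}

\subsection{Proof of Theorem~\ref{T3}}
We may assume that $\cM\ne\varnothing$. Let $Y_1,\ldots,Y_n$ be the rows of a uniformly random matrix in $\cM$, and put $Y_R=(Y_i)_{i\in R}$ for $R\subseteq\Omega$. For $0\le t<n$, denote by $h_t$ the average of $H(Y_i\mid Y_R)$ over all $t$-sets $R$ and all $i\notin R$. Then $n\ge h_0\ge h_1\ge\cdots\ge h_{n-1}\ge0$. The chain rule, averaged over all orderings of the rows, gives
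$$
\log|\cM|=h_0+\cdots+h_{n-1}.
$$
Choose $t<\lceil\delta n\rceil$ with $h_t-h_{t+1}\le\delta^{-1}$. Then $\log|\cM|\le\delta n^2+nh_t$, so it suffices to prove that
\begin{equation}\label{goal}
h_t=O(\delta n\log(1/\delta)).
\end{equation}
Note that $h_t-h_{t+1}$ is the average of $I(Y_i;Y_j\mid Y_R)$ over all $t$-sets $R$ and all distinct $i,j\notin R$.

Fix a $t$-set $R$ and a value of $Y_R$; until further notice, everything is conditioned on this value. For each $i\notin R$, apply Lemma~\ref{part} to the law of $Y_i$. Let $P_i$ be the part containing $Y_i$. For a part $P$, let $\sigma_{i,P}$ be the law of $Y_i$ conditioned on $Y_i\in P$, and put $\sigma_i=\sigma_{i,P_i}$. Thus $\sigma_i$ is a random spread measure with support $P_i$, and
\begin{equation}\label{row}
H(Y_i)\le\delta n+2+\mE\log|P_i|.
\end{equation}

Call a pair $\{i,j\}$ \emph{bad} if $\sigma_i$ and $\sigma_j$ are not linked. This event depends only on $P_i$ and $P_j$. If it occurs, then $\sigma_i\times\sigma_j$ gives the set $\{(x,y)\colon\langle x,y\rangle\in\Lambda_{ij}\}$ mass at most
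$$
2|\Lambda_{ij}|/Q\le2^{-\delta^{-4}},
$$
because $(\log n)^{1/3}\le\delta^{-4}$. On the other hand, the law $\rho_{ij}$ of $(Y_i,Y_j)$ given $(P_i,P_j)$ is supported on this set. By the chain rule for relative entropy and \eqref{KL},
\begin{equation}\label{bad}
I(Y_i;Y_j)=I(P_i;P_j)+\mE\,D(\rho_{ij}\,\|\,\sigma_i\times\sigma_j)\ge\delta^{-4}\Pr(\{i,j\}\text{ is bad}).
\end{equation}

Let $\beta$ be the proportion of bad pairs among all pairs of indices outside $R$. Let $b$ be the proportion of the indices outside $R$ for which \eqref{small} fails, and put $N=n-t$. By Lemma~\ref{clique}, any $L$ of these $bN$ indices contain a bad pair. By Tur\'an's theorem, there are at least $bN(bN/L-1)/2$ bad pairs. Hence, for every outcome,
\begin{equation}\label{turan}
b^2\le L(\beta+1/N).
\end{equation}

Now we average over $R$ and $Y_R$ as well. By \eqref{bad} and the choice of $t$, we have $\mE\beta\le\delta^3$. Then \eqref{turan} gives $\mE b\le(\mE b^2)^{1/2}=O(\delta)$. Since always $\log|P_i|\le n$, it follows from \eqref{row} that
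$$
h_t\le\delta n+2+C\delta n\log(1/\delta)+n\,\mE b.
$$
This proves \eqref{goal}.\qed

\section{Coherent configurations with given intersection numbers}\label{S5}

Fix a coherent configuration $\cX=(\Omega,S)$. A \emph{realization} of $\cX$ is a surjection $c\colon\Omega^2\to S$ such that the sets $c^{-1}(s)$ are the basis relations of a coherent configuration, and $s\mapsto c^{-1}(s)$ is an algebraic isomorphism.

\begin{theorem}\label{real}
The number of realizations of $\cX$ is at most
$$
2^{\,O(n^2(\log\log n)^2/(\log n)^{1/11})}.
$$
\end{theorem}

The set $S$ may be far larger than the lists allowed in Theorem~\ref{T3}. The two lemmas below overcome this difficulty.

\subsection{Characters of small multiplicity}
Let $\cA$ be the adjacency algebra of $\cX$. A realization $c$ defines a faithful representation of $\cA$ on $\mC^\Omega$ that respects conjugate transposition: the element $B=\sum_sb_sA_s$ acts as the matrix $B^c$ with entries
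\begin{equation}\label{entry}
B^c(\alpha,\beta)=b_{c(\alpha,\beta)}.
\end{equation}
For a fiber $\Delta$ of $\cX$, we denote the corresponding fiber of the realization by $\Delta^c$, and identify $1_\Delta$ with its adjacency matrix. Since $|\Delta^c|=|\Delta|$, the trace of $B^c$ does not depend on $c$. So all these representations are equivalent.

For an irreducible character $\chi$ of $\cA$, let $E_\chi$ be its central idempotent and $f_\chi$ its multiplicity in $\mC^\Omega$. Put $n_{\chi\Delta}=\chi(1_\Delta)$. There are at most $n$ irreducible characters, and
\begin{equation}\label{size}
|\Delta|=\sum_\chi n_{\chi\Delta}f_\chi.
\end{equation}
We say that $\chi$ is \emph{small} if there is a fiber $\Delta$ such that
\begin{equation}\label{smallchar}
n_{\chi\Delta}>0\quad\text{and}\quad f_\chi\le|\Delta|/(\log n)^4.
\end{equation}
Let $\cJ$ be the ideal of $\cA$ generated by the idempotents of the small characters. Two basis relations are called \emph{similar} if they lie in the same product of fibers $\Delta\times\Gamma$ and have equal coefficients in every element of $\cJ$. These notions depend on $\cX$ only.

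\begin{lemma}\label{list}
Each similarity class contains at most $(\log n)^8+1$ relations.
\end{lemma}
\begin{proof}
By \eqref{size}, the sum of the numbers $n_{\chi\Delta}$ over the characters that are not small is at most $(\log n)^4$. The codimension of $1_\Delta\cJ1_\Gamma$ in $1_\Delta\cA1_\Gamma$ equals the sum of $n_{\chi\Delta}n_{\chi\Gamma}$ over the same characters, and so is at most $(\log n)^8$. A class of $m$ similar relations in $\Delta\times\Gamma$ gives $m-1$ independent linear functionals on $1_\Delta\cA1_\Gamma$, namely differences of coefficients, that vanish on $1_\Delta\cJ1_\Gamma$.
\end{proof}

For a realization $c$ and a set $T\subseteq\Omega$, denote by $U_T$ the submodule of $\mC^\Omega$ generated by the standard basis vectors $v_\alpha$, $\alpha\in T$. Its orthogonal complement $U_T^\perp$ with respect to the Hermitian inner product is also a submodule.

\begin{lemma}\label{span}
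For every realization $c$, there is a set $T\subseteq\Omega$ with $|T|\le2n/(\log n)^2$ such that $B^c$ vanishes on $U_T^\perp$ for all $B\in\cJ$.
\end{lemma}
\begin{proof}
From each fiber $\Delta^c$ of size at least $(\log n)^4$, choose $\lceil|\Delta|/(\log n)^2\rceil$ vertices uniformly and independently. The set $T$ of all chosen vertices has the required size.

Let $\chi$ and $\Delta$ satisfy \eqref{smallchar}, and expose the vertices chosen from $\Delta^c$ one by one. At a given moment, let $T'$ be the set exposed so far, and let $P$ be the orthogonal projection onto $E_\chi^c\mC^\Omega\cap U_{T'}^\perp$. This module is a sum of $g$ copies of the irreducible module affording $\chi$, where initially $g=f_\chi$. By \eqref{entry}, the diagonal of $E_\chi^c$ is constant on $\Delta^c$. Hence
$$
\sum_{\alpha\in\Delta^c}P(\alpha,\alpha)=n_{\chi\Delta}g,\qquad
0\le P(\alpha,\alpha)\le E_\chi^c(\alpha,\alpha)=\frac{n_{\chi\Delta}f_\chi}{|\Delta|}\quad(\alpha\in\Delta^c).
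$$
So the next vertex $\alpha$ satisfies $Pv_\alpha\ne0$ with probability at least $g/f_\chi$, and in this case $g$ decreases by at least one.

At least $f_\chi(\log n)^2$ vertices are exposed. Therefore the expected final value of $g$ is at most
$$
f_\chi(1-1/f_\chi)^{f_\chi(\log n)^2}\le n\exp(-(\log n)^2)<1/n.
$$
Thus, for some choice of $T$, the module $U_T^\perp$ has no constituent with a small character, as required.
\end{proof}

\subsection{Proof of Theorem~\ref{real}}
For each realization $c$, fix a set $T$ as in Lemma~\ref{span}. The \emph{record} of $c$ consists of $T$ and the values of $c$ on $\Omega\times T$ and on the diagonal. Since $|S|\le n^2$, there are at most $2^{O(n^2/\log n)}$ records.

The record determines the vectors $A_s^cv_\alpha$ for $s\in S$ and $\alpha\in T$, and they span $U_T$. The action of $\cA$ on these vectors is given by the intersection numbers. By Lemma~\ref{span}, the record therefore determines the matrix $B^c$ for every $B\in\cJ$. It also determines the fibers $\Delta^c$. In view of \eqref{entry}, it determines the similarity class of $c(\alpha,\beta)$ for all $\alpha,\beta\in\Omega$.

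By Lemma~\ref{list}, we can label the relations in each similarity class by distinct binary strings of a common length $\ell=O(\log\log n)$. For $1\le j\le\ell$, let $M_j\in\cA$ be the sum of the matrices $A_s$ over all $s$ whose label has $j$th digit $1$. Then $c$ is determined by its record together with the $0/1$ matrices $M_1^c,\ldots,M_\ell^c$.

Fix a record and an index $j$. The inner product of rows $\alpha$ and $\beta$ of $M_j^c$ is the coefficient of $A_{c(\alpha,\beta)}$ in $M_jM_j^{\mathsf T}$. So it belongs to a set of at most $(\log n)^8+1$ integers determined by the record. By Theorem~\ref{T3}, there are at most $2^{O(n^2\log\log n/(\log n)^{1/11})}$ possibilities for $M_j^c$. Multiplying over $j$ and summing over the records completes the proof.\qed

\section{Proofs of Theorems~\ref{T1} and~\ref{T2}}

\begin{proof}[Proof of Theorem~\ref{T2}]
Let $\cX=\WL(X)$, and let $S_0$ be the set of its basis relations contained in the edge set of $X$. Every graph on $\Omega$ that is $\WL_2$-equivalent to $X$ has edge set $c^{-1}(S_0)$ for some realization $c$ of $\cX$. For large $n$, the bound in Theorem~\ref{real} is less than \eqref{bound}.
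\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
We first show that the homogeneous coherent configurations on $\Omega$ fall into at most $2^{O(n^2/\log n)}$ classes under algebraic isomorphism.

Let $(\Omega,S)$ be homogeneous; then $|S|\le n$. Every irreflexive basis relation is a regular digraph, and so a greedy choice gives at least $n/4$ vertex-disjoint arcs in it. Include each vertex in a set $T$ independently with probability $(\log n)^{-2}$. A given basis relation misses $T\times T$ with probability at most $\exp(-n/(4(\log n)^4))$, and $|T|\le2n/(\log n)^2$ with probability at least $1/2$. Hence some set $T$ of at most this size has the property that $T\times T$ meets all basis relations.

Number the basis relations by $1,\ldots,|S|$. Write down $T$ and, for each pair in $T\times\Omega$, the number of the relation containing it. The entries in $T\times T$ determine the transposition on $S$. For $(\alpha,\beta)\in t\cap(T\times T)$, the intersection number $c_{rs}^t$ counts the vertices $\gamma$ with $(\alpha,\gamma)\in r$ and $(\beta,\gamma)\in s^*$, so it is determined as well. There are at most $2^{O(n^2/\log n)}$ possible data, as claimed.

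By Theorem~\ref{real}, the number of homogeneous coherent configurations on $\Omega$ is now at most
$$
2^{\,O(n^2(\log\log n)^2/(\log n)^{1/11})}.
$$
The edge set of a strongly regular or distance-regular graph is either empty or one of the at most $n$ basis relations of such a configuration. For large $n$, all three counts are therefore less than \eqref{bound}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C1}]
Given a Hadamard matrix, change the signs of its columns so that the first row consists of ones, and then replace each $-1$ by $0$. At most $2^n$ Hadamard matrices give the same result, and any two distinct rows of the result have inner product $n/4$ or $n/2$. In the incidence matrix of a symmetric design, the inner products of distinct rows have a common value $\lambda\in\{0,\ldots,n\}$. In both cases the bound follows from Theorem~\ref{T3}.
\end{proof}

\end{document}
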